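\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\ulim}{ulim}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\crys}{\mathrm{cr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\A}{\mathbb A}
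\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\kbar}{\overline{k}}
\newcommand{\rhobar}{\overline{\rho}}

\title{Automorphy lifting in weight 2 over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. Khare and Thorne proved that a geometric representation $\rho:G_F\to\GL_2(\Qpbar)$ of weight 2 over a totally real field $F$ is automorphic if $\rhobar$ is automorphic of weight 2 and irreducible over $F(\zeta_p)$. We extend this theorem to CM fields, for decomposed generic $\rhobar$; over imaginary quadratic fields the genericity is automatic. We assume no conjugate self-duality, no adequacy, and nothing about the local components of the given automorphic lift of $\rhobar$. When $p=5$ and the projective image of $\rhobar$ over $F(\zeta_5)$ is $\PSL_2(\F_5)$, we deduce an automorphy theorem with no hypothesis of residual automorphy.
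\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a number field and $p$ a prime. An irreducible geometric representation $\rho:G_F\to\GL_2(\Qpbar)$ with Hodge--Tate weights $\{0,1\}$ is expected to come from a cusp form of weight 2. An automorphy lifting theorem confirms this when the residual representation $\rhobar$ is known to come from such a form. For totally real $F$ and odd $p$, Khare and Thorne \cite[Theorem 1.1]{KT}, building on \cite{Kis09} and \cite{BLGG}, proved such a theorem with only one further hypothesis: that $\rhobar$ is irreducible over $F(\zeta_p)$. We extend their theorem to CM fields.

\begin{theorem}\label{main}
Let $F$ be a totally real or imaginary CM field, let $p$ be an odd prime, and fix $\iota:\Qpbar\cong\C$. Suppose that the continuous representation $\rho:G_F\to\GL_2(\Qpbar)$ has the following properties.
\begin{enumerate}
\item It is ramified at only finitely many places.
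\item It is de Rham above $p$, and all of its labelled Hodge--Tate weights are $\{0,1\}$.
\item The restriction $\rhobar|_{G_{F(\zeta_p)}}$ is irreducible, and $\rhobar\cong\overline{r_\iota(\pi)}$ for some cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$ of weight 2.
\item If $F$ is imaginary, then $\rhobar$ is decomposed generic.
\end{enumerate}
Then $\rho\cong r_\iota(\pi')$ for a cuspidal automorphic representation $\pi'$ of $\GL_2(\A_F)$ of weight 2.
\end{theorem}

The totally real case is the theorem of \cite{KT}, and we do not reprove it. Condition 4 is recalled in \S\ref{sec:notation}. It follows from condition 3 when $F$ is imaginary quadratic, and also when $F/\Q$ is Galois and $\rhobar$ has non-soluble image (Lemma \ref{generic}).

The closest earlier result over imaginary CM fields is due to Caraiani and Newton \cite[Theorem 5.2]{CN}, following \cite{ACC} and \cite{AKT1}. Their theorem has two hypotheses which are absent from ours. First, when $p=5$ and the projective image of $\rhobar|_{G_{F(\zeta_5)}}$ is $\PSL_2(\F_5)$, they require that $\zeta_5$ not lie in the field cut out by the projective representation. This excludes the case that \cite{KT} settled over totally real fields. Second, they require that at every place above $p$ the representations $\rho$ and $r_\iota(\pi)$ be of the same one of three kinds: potentially crystalline and potentially ordinary, potentially crystalline and not potentially ordinary, or not potentially crystalline. Other recent work goes in different directions. See \cite{Die} for higher weights and \cite{Tho} for small residual image, both over totally real fields, and \cite{OAI} for elliptic curves over imaginary quadratic fields.

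As in \cite{KT}, call a mod 5 representation of a totally real field \emph{exceptional} if its projective image is $\PGL_2(\F_5)$ and the corresponding field contains $\zeta_5$. Because Theorem \ref{main} applies over $F(\zeta_5)$, it allows us to remove the hypothesis of residual automorphy in this case, and in its analogue over CM fields.

\begin{cor}\label{five}
Let $F$ be totally real or imaginary CM, let $p=5$, and let $\rho$ satisfy conditions 1 and 2 of Theorem \ref{main}. Suppose that $\rhobar|_{G_{F(\zeta_5)}}$ is decomposed generic, with projective image conjugate to $\PSL_2(\F_5)$. Then $\rho$ is automorphic. In particular, this holds whenever $F$ is totally real and $\rhobar$ is exceptional.
\end{cor}

The idea of studying $\PGL_2(\F_5)$-representations of a totally real field over a quadratic CM extension is due to Allen, Khare and Thorne. Their result \cite[Theorem 4.1]{AKT2} omits the exceptional case.

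Two steps of the proof in \cite{KT} are unavailable over a CM field, and we now explain what replaces them. The first concerns the dual Selmer group. For $p=5$ it may contain a \emph{Lie class}, which no Taylor--Wiles prime can kill. In \cite{KT} this class is removed by a Steinberg condition at an auxiliary prime, and that prime is then removed from the level modulo $p^N$ by means of Shimura curves. We leave the class alive. It contributes one extra generator and one extra relation to the patched deformation ring. Although Taylor--Wiles primes cannot detect the Lie class, they can detect its liftings to first order deformations of $\rhobar$. We use this to arrange that the extra relation begins with a quadratic form of rank at least 3 (Proposition \ref{presentation}). Such a relation creates no new irreducible components.

The second step concerns the places above $p$. Over a totally real field one first replaces $\pi$ by a congruent form with the same local behaviour as $\rho$. Over a CM field the congruent classes may all be torsion. We work instead with the Euler characteristic of the patched cohomology at the generic point of each component. Two such Euler characteristics can be compared when the components meet in codimension one in characteristic $p$. This is the form that Taylor's argument \cite{Tay} takes in \cite[\S6.3]{ACC}; at $p$ it is in the spirit of \cite{GK}. We prove that over a sufficiently ramified field the tame cuspidal potentially Barsotti--Tate lifting ring of the trivial representation has irreducible spectrum (Proposition \ref{cuspidal}). This links all the crystalline components to one another. The ordinary lifting space in weight 4 then links them to the non-crystalline component.

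One would like to remove condition 4 in general, and we have not done so. It enters through Hevesi's local-global compatibility theorem for torsion classes \cite{Hev}. Compatibility in characteristic 0 is now known without it \cite{AHTW}, but the torsion statements of that paper have an error term, which our arguments in characteristic $p$ cannot absorb.

The paper is organized as follows. We fix notation in \S\ref{sec:notation} and prove the group theoretic lemmas in \S\ref{sec:groups}. In \S\ref{sec:galois} we study the local lifting rings and construct the quadratic relation. In \S\ref{sec:cohomology} we collect what we need about the cohomology of arithmetic groups. We prove the theorem under favourable local hypotheses in \S\ref{sec:RT}, and in general in \S\ref{sec:deduction}.

\section{Notation and normalizations}\label{sec:notation}

\paragraph*{Galois groups.} Our normalizations are those of \cite{KT}. Frobenius elements are geometric, the Artin map sends uniformizers to Frobenius elements, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. For a finite place $v$ of $F$ we write $k(v)$ for the residue field, $q_v$ for its order, and $\varpi_v$ for a uniformizer. The set of $p$-adic places is $S_p$. Throughout, $p$ is odd.

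\paragraph*{Coefficients.} We fix a finite extension $E$ of $\Q_p$ in $\Qpbar$, with integers $\cO$, uniformizer $\lambda$ and residue field $k$, and enlarge it when necessary. In particular $k$ contains the eigenvalues of all elements in the image of $\rhobar$.

\paragraph*{Automorphic representations.} A cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$ has \emph{weight 2} if $\pi_\infty$ has the infinitesimal character of the trivial representation. We write $r_\iota(\pi)$ for its Galois representation \cite{HLTT,Sch15}. At almost every place $w$ the characteristic polynomial of $\Frob_w$ is given by the eigenvalues on $\iota^{-1}\pi_w$ of the coefficients of $X^2-T_wX+q_wS_w$.

\paragraph*{Genericity.} A representation $\rhobar:G_F\to\GL_2(k)$ is \emph{decomposed generic} \cite[Definition 4.3.1]{ACC} if there is a prime $l\neq p$, totally split in $F$, such that for every $v|l$ the representation $\rhobar$ is unramified at $v$ and the ratio of the eigenvalues of $\rhobar(\Frob_v)$ is not $l^{\pm1}$. By the Chebotarev density theorem there are then infinitely many such $l$, and the condition is unchanged by twisting.

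\paragraph*{Taylor--Wiles places.} A \emph{Taylor--Wiles place of level $N\geq1$} is a place $v$, unramified and of degree one over $\Q$, such that $q_v\equiv1\bmod p^N$, $\rhobar$ is unramified at $v$, and $\rhobar(\Frob_v)$ has distinct eigenvalues. We always choose one of the eigenvalues and call it $\alpha_v$.

\section{Some group theory}\label{sec:groups}

In this section $\rhobar:G_F\to\GL_2(k)$ is absolutely irreducible on $G_{F(\zeta_p)}$.

\subsection{Decomposed generic representations}

Criteria of the following kind appear in \cite{AKT2} and \cite{CN}.

\begin{lemma}\label{generic}
Let $\widetilde F$ be the Galois closure of $F$ over $\Q$. If $[F:\Q]=2$, or if $\rhobar(G_{\widetilde F})$ is not soluble, then $\rhobar$ is decomposed generic.
\end{lemma}
\begin{proof}
Let $D$ be the image of $G_{\widetilde F(\zeta_p)}$ in $\PGL_2(k)^{[F:\Q]}$ under the conjugates of $\rhobar$. By the Chebotarev density theorem it is enough to find an element of $D$ of order prime to $p$ which is non-trivial in every factor.

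In the first case, the two projections of $D$ are isomorphic and are not $p$-groups. Choose a Sylow subgroup of $D$ for a prime other than $p$ dividing their order. It is not the union of the kernels of its two projections, since both are proper subgroups.

In the second case, Dickson's classification shows that the last term of the derived series of $D$ is a subdirect product of non-abelian simple groups. By Goursat's lemma it is a product of simple groups, and each projection is the projection to one of these, up to isomorphism. Choose an involution in each simple factor.
\end{proof}

\subsection{Lie classes and their liftings}

Let $W=\ad^0\rhobar$, identified with its dual by the trace pairing. Let $\Gamma=G_{F(\zeta_{p^\infty})}$, let $\Gamma_0\subset\Gamma$ be the subgroup on which $\rhobar$ is scalar, and let $H=\Gamma/\Gamma_0$. Call $g\in\Gamma$ \emph{regular} if $\rhobar(g)$ has distinct eigenvalues. A class in $H^1(F,W(1))$ is a \emph{Lie class} if it vanishes on $\Gamma_0$. The next lemma is standard; compare \cite[\S2]{DDT}.

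\begin{lemma}\label{basic}
\begin{enumerate}
\item We have $W^\Gamma=0$. Thus $H^1(F,W)$ and $H^1(F,W(1))$ inject into $H^1(\Gamma,W)$.
\item If $p$ divides $\#H$, then $W$ is an irreducible $k[H]$-module.
\item The linear forms $x\mapsto\tr(x\rhobar(g))$, with $g$ regular, span the dual of $W$.
\item We have $\dim_kH^1(H,W)\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\rhobar(\Gamma)$ is normal of $p$-power index in $\rhobar(G_{F(\zeta_p)})$. If it were reducible over $\kbar$, it would be scalar or have exactly two stable lines. As $p$ is odd, $G_{F(\zeta_p)}$ would have a stable line in either case. This proves 1.

If $p|\#H$, then $H$ contains two unipotent elements with different fixed lines. Each acts on $W\cong\Sym^2\otimes\det^{-1}$ as a single Jordan block, and the fixed vector of one is a cyclic vector for the other. This proves 2. In this case 3 follows, since the span in question is a submodule, non-zero because $H$ is not a $p$-group. If $p\nmid\#H$, then every element outside $\Gamma_0$ is regular, and 3 follows from Burnside's theorem.

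If a Sylow $p$-subgroup of $H$ has order $p$, with generator $u$, then $H^1(H,W)$ embeds in the line $W/(u-1)W$. If its order is larger, then $H$ is conjugate to $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$ with $q>p$, and $H^1(H,W)=0$ by \cite[Lemma 2.48]{DDT}. This proves 4.
\end{proof}

For a cocycle $h\in Z^1(G_F,W)$, let $\rho_h=(1+th)\rhobar$ be the corresponding lifting to $k[t]/(t^2)$, and let $W_h=\ad^0\rho_h$. There is an exact sequence
\begin{equation}\label{Wh}
0\longrightarrow W\stackrel{t}{\longrightarrow}W_h\longrightarrow W\longrightarrow0.
\end{equation}
It is self-dual under the coefficient of $t$ in the trace pairing. The second part of the next lemma is the key to our treatment of Lie classes.

\begin{lemma}\label{detect}
Let $N\geq1$. Each of the following classes has non-zero restriction to $G_{F_v}$ for infinitely many Taylor--Wiles places $v$ of level $N$:
\begin{enumerate}
\item a class in $H^1(F,W(1))$ which is not a Lie class;
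\item a class in $H^1(F,W_h(1))$ which maps to a non-zero Lie class, provided that $h(\Gamma_0)\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case let $\phi$ be a cocycle representing the class. It is enough to find a regular $g$ with $\tr(\phi(g)\rhobar(g))\neq0$. Indeed, this trace vanishes for coboundaries, and $g$ can be approximated by Frobenius elements at Taylor--Wiles places of level $N$. Choose $n\in\Gamma_0$ with $\phi(n)\neq0$, and a regular $g$ with $\tr(\phi(n)\rhobar(g))\neq0$. Then $g$ or $ng$ has the required property.

In the second case let $\Phi=\phi+t\psi$ be a cocycle. For the same reason, it is enough to rule out that $\tr(\Phi(g)\rho_h(g))=0$ for all regular $g$. Suppose that this holds. On $\Gamma$ the cocycle relation gives
\begin{equation}\label{cocycle}
\psi(gg')=\psi(g)+g\psi(g')+[h(g),g\phi(g')],
\end{equation}
and $\phi(\Gamma_0)=0$. For $n\in\Gamma_0$ and regular $g$ we have
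\[
\Phi(ng)=t\psi(n)+(1+th(n))\Phi(g)(1-th(n)),
\]
while $\rho_h(ng)$ is a scalar multiple of $(1+th(n))\rho_h(g)$. Our supposition for $g$ and $ng$ therefore gives
\[
\tr(\psi(n)\rhobar(g))=-\tr(h(n)\phi(g)\rhobar(g)).
\]
Choose three regular elements whose linear forms are a basis of the dual of $W$. The three resulting equations show that there is $L\in\End_k(W)$ with $\psi(n)=Lh(n)$ for all $n\in\Gamma_0$.

Now let $g\in\Gamma$ be arbitrary, and apply \eqref{cocycle} to both sides of $gn=(gng^{-1})g$. With $x=h(gng^{-1})=gh(n)$, we obtain
\[
(gLg^{-1}-L)x=[x,\phi(g)].
\]
Since $H^1(H,W)\neq0$, the order of $H$ is divisible by $p$. Thus $W$ is irreducible, and $h(\Gamma_0)$ spans it. It follows that the image of $\phi|_\Gamma$ under $\ad:W\to\End_k(W)$ is a coboundary. But $\ad$ has an equivariant left inverse, because the form $\tr(\ad x\ad y)=4\tr(xy)$ is non-degenerate. Hence $\phi|_\Gamma$ is a coboundary, contrary to Lemma \ref{basic}.
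\end{proof}

\section{Galois theory}\label{sec:galois}

\subsection{Local lifting rings}\label{sec:local}

Let $K$ be a finite extension of some $\Q_l$, containing $\zeta_p$, with residue field $\F_q$. Let $R_K$ be the universal ring for liftings of the trivial representation $G_K\to\GL_2(k)$ with determinant $\epsilon^{-1}$. Put $\delta=[K:\Q_p]$ if $l=p$, and $\delta=0$ otherwise.

By a \emph{component} we mean an irreducible closed subset of $\Spec R_K$ of dimension $4+\delta$ whose generic point has characteristic 0. A \emph{branch} of a component is an irreducible component of its special fibre; it has dimension $3+\delta$. Only finitely many components will occur, and we take $E$ so large that they and their branches are geometrically irreducible.

Suppose first that $l\neq p$. Let $\chi:\F_q^\times\to\cO^\times$ be a character of order dividing $p$, regarded also as a character of inertia. Let $Z^\chi\subset\Spec R_K$ be the locus where every element $g$ of inertia has characteristic polynomial $(X-\chi(g))(X-\chi(g)^{-1})$. The following is the fixed determinant form of \cite[Proposition 3.1]{Tay}; see also \cite[\S5]{CN}.

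\begin{prop}\label{taylor}
The set $Z^1$ is a union of components, no two of which share a branch. If $\chi\neq1$, then $Z^\chi$ is a single component, with the same special fibre as $Z^1$.
\end{prop}

Now suppose that $l=p$. A \emph{cuspidal type} is a tame inertial type $\tau=\eta\oplus\eta^{-1}$, where $\eta$ is a character of $\F_{q^2}^\times/\F_q^\times$ with $\eta^2\neq1$. It corresponds to a self-dual cuspidal representation of $\PGL_2(\F_q)$ of dimension $q-1$, in which we fix a lattice $\Theta$. We consider the Zariski closures in $\Spec R_K$ of the following sets of $\Qpbar$-points:
\begin{itemize}
\item $Z^\crys$: crystalline, with Hodge--Tate weights $\{0,1\}$;
\item $Z^\tau$: potentially crystalline of type $\tau$, with Hodge--Tate weights $\{0,1\}$;
\item $Z^{\st,n}$, for $n=0,1$: semistable, with Hodge--Tate weights $\{-n,n+1\}$.
\end{itemize}
Each is a union of components \cite{Kis08}.

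Every irreducible representation $\sigma$ of $\PGL_2(\F_q)$ over $k$ is the reduction of a representation $\bigotimes_{j:K\to E}\Sym^{a_j-b_j}\cO^2\otimes\det^{b_j}$ of $\GL_2(\cO_K)$. Here $0\leq a_j-b_j\leq p-1$, and $(a_j,b_j)\neq(0,0)$ for at most one $j$ above each embedding of $\F_q$. Let $Z^\sigma$ be the intersection of $\Spec R_K/\lambda$ with the crystalline lifting space of Hodge--Tate weights $\{b_j,a_j+1\}$ and unrestricted determinant.

\begin{prop}\label{weights}
Let $B$ be a branch of a component of $Z^\crys$.
\begin{enumerate}
\item It lies on only one component of $Z^\crys$.
\item If the trivial representation is a constituent of $\Theta/\lambda$, then $B\subset Z^\tau$.
\item If $\sigma$ is non-trivial and $\dim\sigma<q$, then $B\not\subset Z^\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
We recall the main results of \cite{CEGS2}, which use \cite{GK} and \cite{GLS}. The Serre weights $\sigma$ of dimension less than $q$ label distinct irreducible components $\mathcal X^\sigma$ of the reduced Emerton--Gee stack \cite{EG}, all of dimension $\delta$. The $\kbar$-points of $\mathcal X^\sigma$ are exactly the representations with a crystalline lift of the weights attached above to $\sigma$. The special fibre of the Barsotti--Tate stack is generically reduced, with underlying reduced stack $\mathcal X^{\mathbf 1}$. That of the potentially Barsotti--Tate stack of type $\tau$ is supported on the union of the $\mathcal X^\sigma$ for the constituents $\sigma$ of $\Theta/\lambda$.

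The lifting rings with unrestricted determinant are versal rings of these stacks. Since $p$ is odd, the potentially Barsotti--Tate ones are power series rings in one variable, corresponding to unramified twists, over the rings with fixed determinant. Thus the ring of $Z^\crys$ is a discrete valuation ring at the generic point of $B$, which gives 1. Part 2 is immediate. If $B\subset Z^\sigma$, the unramified twists of $B$ would give a subset of dimension $4+\delta$ in the pullback of $\mathcal X^{\mathbf 1}\cap\mathcal X^\sigma$ to the versal ring. This is impossible, because that intersection has dimension less than $\delta$.
\end{proof}

\begin{lemma}\label{type}
There is a cuspidal type for which $\Theta/\lambda$ has a trivial constituent.
\end{lemma}
\begin{proof}
Let $P$ be the projective envelope of $k$ as an $\cO[\PGL_2(\F_q)]$-module. By Brauer reciprocity, an irreducible representation occurs in $P[1/p]$ as often as $k$ occurs in its reduction. So $P[1/p]$ is the sum of the trivial representation, $a$ principal series of dimension $q+1$, and $b$ cuspidal representations, for some $a,b\geq0$. On the upper unipotent subgroup the trivial character has multiplicity $1+2a$, and each other character has multiplicity $a+b$. As $P$ is free over this subgroup, $b=a+1>0$.
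\end{proof}

\subsection{A cuspidal lifting ring}

\begin{prop}\label{cuspidal}
Suppose that $K/\Q_p$ has residue degree $f\geq2$ and ramification index $e$ divisible by $2(p-1)$. Then $Z^\tau$ is a single component, for every cuspidal type $\tau$.
\end{prop}

The method of connecting lattices by rational curves goes back to \cite{Kis09}. For unramified $K$ and irreducible residual representations, connectedness results with descent data were proved in \cite{CDM}.

\begin{proof}
It is enough to treat the ring with unrestricted determinant. Let $m=q^2-1$, and let $K'$ be obtained from the unramified quadratic extension of $K$ by adjoining an $m$th root of a uniformizer of $K$. By \cite[\S\S4--5]{CEGS1}, the spectrum of our ring is the image of a projective morphism from a normal scheme, with the following geometric closed fibre $Y$. Its $\kbar$-points are the Breuil--Kisin modules $\fM$ of height at most 1, with descent data from $K'$ to $K$ of type $\tau$, which satisfy the strong determinant condition and are lattices in the trivial \'etale $\varphi$-module of rank 2. A connected normal scheme is irreducible, so it is enough to prove that $Y$ is connected.

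\emph{Description of $Y$.} Put $t=u^m$. The trivial \'etale $\varphi$-module is a sum of copies of $\kbar((u))^2$ indexed by $j\in\Z/2f$. Frobenius shifts the index and sends $u$ to $u^p$. On the $j$th copy, inertia multiplies $u$ by a character $\omega_j$ of order $m$, with $\omega_j^p=\omega_{j-1}$. A lattice $(\fM_j)$ is stable under $\Gal(K'/K)$ if and only if $\fM_{j+f}=\fM_j$ and each $\fM_j$ has a basis $u^{a_1}b_1,u^{a_2}b_2$ with $b_1,b_2\in\kbar((t))^2$. Write $\overline\eta=\omega_j^{c_j}$. The lattice has type $\tau$ if $\{a_1,a_2\}\equiv\{c_j,-c_j\}\bmod m$. Put
\[
A_j=\{\pm c_j/m\}+\Z\qquad(j\in\Z/f).
\]
Then $pA_{j-1}\subset A_j$. Since $\eta^2\neq1$, the set $A_j$ is disjoint from $\frac12\Z$, and has exactly one element between any two consecutive points of $\frac12\Z$.

The height condition is $t^e\fM_j\subset\varphi^*\fM_{j-1}\subset\fM_j$. The determinant condition says that each of the $m$ isotypic pieces of $\varphi^*\fM_{j-1}/t^e\fM_j$ under inertia has dimension $e$. It forces $\det\fM_j=t^{e/(p-1)}\kbar[[u]]$ for all $j$. We therefore put $h=e/2$ and $\fN_j=t^{-h/(p-1)}\fM_j$; note that $h/(p-1)\in\Z$.

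For lattices of determinant $\kbar[[u]]$, let $d(\fN,\fN')$ be the least $r\in\frac1m\Z$ with $t^r\fN\subset\fN'$. This is a metric, invariant under $\SL_2(\kbar((u)))$, and $\varphi^*$ multiplies it by $p$. Let $\fN(s)$ be the lattice with basis $t^se_1,t^{-s}e_2$. Then $d(\fN(s),\fN(s'))=|s-s'|$ and $\varphi^*\fN(s)=\fN(ps)$. We obtain
\[
Y(\kbar)=\bigl\{(\fN_j)_{j\in\Z/f}\ :\ \fN_j\in\SL_2(\kbar((t)))\cdot\fN(c_j/m),\ \ d(\fN_j,\varphi^*\fN_{j-1})\leq h\bigr\}.
\]
The determinant condition does hold for every such tuple: $\fN_j$ and $\varphi^*\fN_{j-1}$ lie in the same $\SL_2(\kbar((t)))$-orbit, so their isotypic pieces have equal covolumes.

The constant diagonal torus acts on the projective variety $Y$, so every connected component contains a fixed point. The fixed points are the tuples $(\fN(s_j))$ with $s$ in the set
\[
\Sigma=\Bigl\{s\in\prod_jA_j\ :\ |s_j-ps_{j-1}|\leq h\text{ for all }j\Bigr\}.
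\]
Considering a coordinate of largest absolute value shows that $|s_j|\leq h/(p-1)$ for all $s\in\Sigma$ and all $j$. The inequality is strict, because $s_j\notin\Z$.

\emph{Joining two fixed points.} Suppose that $s,s'\in\Sigma$ differ only at $j$, and that $s_j,s'_j$ are consecutive in $A_j$. They are then $w\pm r$ for some $w\in\frac12\Z$ and $r>0$. Let $\SL_2(\kbar)$ act through the basis $t^we_1,t^{-w}e_2$. It is a subgroup of $\SL_2(\kbar((t)))$, it fixes $\fN(w)$, and one of its orbits contains both $\fN(w+r)$ and $\fN(w-r)$. Every $\fN$ in this orbit is at distance $r$ from $\fN(w)$, so
\begin{align*}
d(\fN,\fN(ps_{j-1}))&\leq r+|w-ps_{j-1}|=\max_\pm|w\pm r-ps_{j-1}|\leq h,\\
d(\varphi^*\fN,\fN(s_{j+1}))&\leq pr+|pw-s_{j+1}|=\max_\pm|p(w\pm r)-s_{j+1}|\leq h.
\end{align*}
As $f\geq2$, we may therefore move the $j$th lattice through this orbit, keeping the others fixed, without leaving $Y$. So $s$ and $s'$ lie on the same connected component.

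\emph{Joining all fixed points.} Let $s\in\Sigma$, choose $j$ with $|s_j|$ maximal, and suppose that $|s_j|>\frac12$. By symmetry we may assume $s_j>0$. Let $s'_j>0$ be the element of $A_j$ preceding $s_j$. We have
\[
ps_{j-1}-h\leq ps_j-h<s_j,
\]
and $ps_{j-1}-h\in A_j$, so $ps_{j-1}-h\leq s'_j$. Also $s_{j+1}-ps'_j<s_{j+1}<h$. The other two inequalities involving $s_j$ only improve when it decreases. Thus replacing $s_j$ by $s'_j$ gives a point of $\Sigma$ on the same connected component.

After finitely many such steps we reach a point with all $|s_j|<\frac12$. Since $h\geq p-1\geq(p+1)/2$, all $2^f$ points of $\prod_jA_j$ with this property belong to $\Sigma$. They are joined to one another by changing one sign at a time. Hence $Y$ is connected.
\end{proof}

\subsection{Ordinary liftings}

We still assume that $K/\Q_p$ is finite and contains $\zeta_p$. The next lemma is a variant of calculations in \cite{Ger} and \cite{Sno}.

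\begin{lemma}\label{ordinary}
For $n=0,1$ there is a closed subset $Z^{\ord,n}\subset\Spec R_K$ whose $\Qpbar$-points are the liftings with a subrepresentation $\alpha\epsilon^n$, $\alpha$ unramified. These sets have the following properties.
\begin{enumerate}
\item $Z^{\ord,0}$ is the union of two components $C^\ord$ and $C^\st$. The first lies in $Z^\crys$. The second contains every non-crystalline semistable lifting of Hodge--Tate weights $\{0,1\}$.
\item Each of $C^\ord$, $C^\st$ has a single branch, and these branches are distinct.
\item $Z^{\ord,1}$ is a single component, and it contains both of these branches.
\item At the generic point of $C^\ord$, the element $\alpha(\Frob)$ is transcendental over $E$. It is a unit on the normalization of $C^\ord$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\alpha$ be the unramified character with values in $\cO[[a]]^\times$ such that $\alpha(\Frob)=1+a$. Let $X_n\subset\mathbb P^1_{R_K[[a]]}$ be the scheme of lines on which the universal lifting acts by $\alpha\epsilon^n$. On $X_n$ the function $a$ satisfies a monic equation over $R_K$, so $X_n$ is proper over $R_K$. We define $Z^{\ord,n}$ to be its image. The reduced closed fibre of $X_n$ is $\mathbb P^1_k$, and $X_0\otimes k=X_1\otimes k$ because $\epsilon\equiv1\bmod\lambda$.

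The maximal pro-$p$ quotient of $G_K$ is a Demushkin group, with $\delta+2$ generators and one relation. The completed local ring of $X_n$ at a closed point is therefore
\[
\cO'[[a,z,y_1,\dots,y_{\delta+2}]]\big/\textstyle\bigl(\sum_ic_iy_i\bigr),\qquad c_i\in\cO[[a]].
\]
Here $\cO'/\cO$ is unramified, $z$ is a coordinate on $\mathbb P^1$, and the $y_i$ are the upper right entries of the images of the generators. The quotient $\cO[[a]]/(c_i)_i$ is $H^2(K,\cO[[a]](\alpha^2\epsilon^{2n+1}))$. By Tate duality, the $c_i$ generate the same ideal as the elements $(\alpha^2\epsilon^{2n})(g)-1$, $g\in G_K$.

For $n=1$ this ideal has height 2. The linear form $\sum c_iy_i$ then has coprime coefficients, so it is irreducible. Thus the local rings of $X_1$ at closed points are domains. As its closed fibre is connected, $X_1$ is irreducible.

For $n=0$ the ideal is $(a)$, and after a change of coordinates the equation is $ay_1=0$. The locus $a=0$ and the closure of the locus $a\neq0$ are thus regular, have regular special fibres, and contain the reduced closed fibre. So they and their special fibres are irreducible. Let $C^\st$ and $C^\ord$ be their respective images.

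The map $X_n\to\Spec R_K$ has finite fibres over non-scalar representations, so all these images have the asserted dimensions. The trace is identically 2 on the special fibre of $C^\st$, but not on that of $C^\ord$. This proves 2 and 3. An extension of $\alpha^{-1}\epsilon^{-1}$ by $\alpha$ is crystalline if $\alpha^2\neq1$, and every non-crystalline semistable lifting of weights $\{0,1\}$ is such an extension with $\alpha=1$. This proves 1. Finally, for $n=0$ and in characteristic 0 the line is the space of inertial invariants. So the closure of $a\neq0$ is proper and birational over $C^\ord$, and 4 follows from the description of its local rings.
\end{proof}

\subsection{Auxiliary primes}\label{sec:aux}

Let $F$ be totally complex of degree $2d$, and let $S\supset S_p$ be a finite set of finite places. Let $\rhobar:G_{F,S}\to\GL_2(k)$ have determinant $\overline\epsilon^{-1}$, be absolutely irreducible on $G_{F(\zeta_p)}$, and be trivial on $G_{F_v}$ for all $v\in S$. Put $R_S=\widehat\bigotimes_{v\in S}R_{F_v}$.

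For a finite set $Q$ of Taylor--Wiles places, let $R_Q$ be the universal ring for deformations of $\rhobar$ which are unramified outside $S\cup Q$ and have determinant $\epsilon^{-1}$. Choose a representative of the universal deformation over $R_Q$ which lifts a fixed representative over $R_\emptyset$. Framing at each $v\in S$ by a point of the formal group of $\PGL_2$, we get the $R_S$-algebra
\[
R_Q^\square=R_Q\widehat\otimes_\cO\cT,\qquad\cT=\cO[[z_1,\dots,z_{3\#S}]].
\]

Let $A$ be a complete Noetherian local ring with residue field $k$. We call $b\in A[[x_1,\dots,x_g]]$ \emph{non-degenerate} if the lowest non-zero homogeneous term of its image in $k[[x_1,\dots,x_g]]$ is a linear form, or a quadratic form of rank at least 3.

\begin{lemma}\label{domain}
If $A$ is a domain and $b$ is non-degenerate, then $A[[x_1,\dots,x_g]]/(b)$ is a domain of dimension $\dim A+g-1$, faithfully flat over $A$.
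\end{lemma}
\begin{proof}
After a linear change of variables, Weierstrass preparation shows that the ring is finite and free over $A[[x_1,\dots,x_{g-1}]]$, with a basis of powers of $x_g$. Choose an injective local homomorphism from $A$ to a complete discrete valuation ring $A'$. The same basis shows that our ring embeds in $A'[[x_1,\dots,x_g]]/(b)$. The lowest term of the reduction of $b$ is absolutely irreducible, so $b$ is irreducible in the factorial ring $A'[[x_1,\dots,x_g]]$.
\end{proof}

\begin{prop}\label{presentation}
There is an integer $r$ with the following property. For every $N\geq1$ there exist a set $Q$ of $r$ Taylor--Wiles places of level $N$, a non-degenerate element $b$, and a surjection of $R_S$-algebras
\[
R_S[[x_1,\dots,x_g]]/(b)\longrightarrow R_Q^\square,\qquad g=r-3d+1.
\]
\end{prop}
\begin{proof}
A place of level $N$ also has every smaller level. It is therefore enough to find such sets with $\#Q$ bounded independently of $N$.

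Let $Q$ be a set of Taylor--Wiles places and $M$ a finite $k[G_{F,S\cup Q}]$-module. For $T=S$ or $Q$, let $H^*_T(M)$ be the cohomology of
\[
\mathrm{Cone}\Bigl(C^\bullet(G_{F,S\cup Q},M)\to\bigoplus_{v\in T}C^\bullet(G_{F_v},M)\Bigr)[-1].
\]
Poitou--Tate duality identifies the dual of $H^i_S(M)$ with $H^{3-i}_Q(M^\vee(1))$, functorially in $M$ \cite[Chapter 6]{Nek}. Put
\begin{align*}
\cV_Q&=\ker\Bigl(H^1(G_{F,S\cup Q},W)\to\bigoplus_{v\in S}H^1(F_v,W)\Bigr),\\
\mathcal D_Q&=\ker\Bigl(H^1(G_{F,S\cup Q},W(1))\to\bigoplus_{v\in Q}H^1(F_v,W(1))\Bigr).
\end{align*}
Then $H^0_S(W)=H^3_S(W)=0$. We have $H^1_S(W)=\cV_Q\oplus\bigoplus_{v\in S}W$, where a cocycle $h$ which vanishes on each $G_{F_v}$, $v\in S$, gives the cocycle $(h,0)$ of the cone. By duality, $\dim H^2_S(W)=\#Q+\dim\mathcal D_Q$. The local and global Euler characteristic formulas give $\dim H^2_S(W)-\dim H^1_S(W)=3d$. Hence $R_Q^\square$ is topologically generated over $R_S$ by
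\begin{equation}\label{count}
\dim\cV_Q+3\#S=\#Q-3d+\dim\mathcal D_Q
\end{equation}
elements.

\emph{Choice of $Q$.} The group $\mathcal D_Q$ lies in the finite group $H^1(G_{F,S},W(1))$. By Lemma \ref{detect} there is a set $Q_0$ of level $N$ such that $\mathcal D_{Q_0}$ consists of Lie classes. We can take $\#Q_0$ independent of $N$ and at least $3d+3\#S+4$. By Lemma \ref{basic}, $\dim\mathcal D_{Q_0}\leq1$. By the same lemma and \eqref{count}, there is a 3-dimensional subspace $\cV'\subset\cV_{Q_0}$ in which no non-zero class vanishes on $\Gamma_0$.

Consider the pairs $(h,\Phi)$, where $h$ runs through representatives of the non-zero classes in $\cV'$, and $\Phi\in H^1(G_{F,S\cup Q_0},W_h(1))$ maps to a non-zero Lie class. By \eqref{Wh} their number is bounded in terms of $\#Q_0$. For each pair, use Lemma \ref{detect} to add to $Q_0$ a new place of level $N$ at which $\Phi$ is locally non-trivial. Call the resulting set $Q$.

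If $\mathcal D_Q=0$, we finish by adding a superfluous variable $x_g$ and taking $b=x_g$. Otherwise $\mathcal D_Q$ is spanned by a Lie class $\phi$. Lift it to $H^1_Q(W(1))$, and let $\ell$ be the corresponding linear form on $H^2_S(W)$. For $h\in\cV_Q$ let $\partial_h:H^1_S(W)\to H^2_S(W)$ be the connecting map of \eqref{Wh}. It vanishes on $\bigoplus_{v\in S}W$, because $G_{F_v}$ acts trivially on $W_h$ for $v\in S$. Put
\[
\beta(h,h')=\ell(\partial_hh')\qquad(h,h'\in\cV_Q).
\]

\emph{The form $\beta$ comes from a relation.} We have $R_Q^\square\otimes_{R_S}k=\overline R[[z_1,\dots,z_{3\#S}]]$, where $\overline R$ classifies the deformations to $k$-algebras which are trivial at $S$. Write $\overline R=P/I$, where $P=k[[\cV_Q^\vee]]$ has maximal ideal $\fn$ and $I\subset\fn^2$. Choose a continuous set-theoretic lift to $P/\fn^3$, with the given determinant, of the universal deformation over $P/\fn^2$. Its coboundary and its restrictions to the $G_{F_v}$, $v\in S$, define the obstruction class
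\[
o\in H^2_S(W)\otimes\fn^2/\fn^3.
\]
The obstruction vanishes over $P/(I+\fn^3)$. So the quadratic form $(\ell\otimes1)(o)$ is the quadratic term of an element $\overline b\in I$.

To compute it, push $o$ forward along the map $P\to k[t,t']/(t^2,t'^2)$ given by $x\mapsto x(h)t+x(h')t'$. This sends a quadratic form to $tt'$ times the value of its polar form at $(h,h')$. As set-theoretic lift we may now take $(1+t'h')\rho_h$, which is trivial at $S$. Its coboundary is $tt'$ times the cocycle $(g,g')\mapsto[h(g),gh'(g')]$, which represents $\partial_hh'$. Thus $\beta$ is the polar form of the quadratic term of $\overline b$.

\emph{The form $\beta$ has rank at least 3.} Suppose that a non-zero $h\in\cV'$ lies in its radical. Then $\ell$ vanishes on the image of $\partial_h$, which is the kernel of $H^2_S(W)\to H^2_S(W_h)$. So $\ell$ extends to $H^2_S(W_h)$. By duality and the self-duality of \eqref{Wh}, $\phi$ lifts to a class $\Phi\in H^1(G_{F,S\cup Q},W_h(1))$ which is locally trivial at every place of $Q$. Both $W_h$ and $\Phi$ are unramified at $Q-Q_0$, so $(h,\Phi)$ is one of the pairs considered above. This contradicts the choice of $Q$.

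By \eqref{count}, our presentation of $R_Q^\square\otimes_{R_S}k$ has $\#Q-3d+1$ generators. Lift it to a presentation of $R^\square_Q$ over $R_S$, and lift $\overline b$ to an element $b$ of the kernel.
\end{proof}

\section{Cohomology of arithmetic groups}\label{sec:cohomology}

In this section and the next, $F$, $S$ and $\rhobar$ are as in \S\ref{sec:aux}, and we make the following further assumptions.
\begin{enumerate}
\item[(a)] $F$ is CM, with maximal totally real subfield $F^+$, and $\rhobar$ is decomposed generic.
\item[(b)] $S$ is stable under complex conjugation, and $S-S_p$ contains places of two different residue characteristics. Every prime which ramifies in $F$ or lies below $S$ splits in an imaginary quadratic subfield of $F$.
\item[(c)] Every $p$-adic place of $F^+$ has local degree less than $d/4$. For $v\in S_p$, the field $F_v$ satisfies the hypotheses of Proposition \ref{cuspidal}.
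\end{enumerate}

\subsection{Coefficient systems}

Let $G=\PGL_2$, and let $\Iw_v\subset G(\cO_{F_v})$ be the standard Iwahori subgroup. For $v\in S-S_p$ fix a character $\chi_v$ of $k(v)^\times$ of order $p$. We view it as a character of $\Iw_v$ through the ratio of the diagonal entries. For $v\in S_p$ fix a cuspidal type $\tau$ as in Lemma \ref{type}, and put
\[
L_n=\bigotimes_{F_v\to E}\Sym^{2n}\cO^2\otimes\det{}^{-n}\qquad(n=0,1).
\]
A \emph{datum at $v$} is a row of the following table. It consists of a level $\cK_v$, a representation $V_v$ of $\cK_v$, a closed subset $Z_v\subset\Spec R_{F_v}$, and a set of \emph{admissible} components.
\[
\begin{array}{lllll}
\text{datum}&\cK_v&V_v&Z_v&\text{admissible components}\\ \hline
(\chi),\ v\nmid p,\ \chi\in\{1,\chi_v\}&\Iw_v&\cO(\chi)&Z^\chi&\text{those of }Z^\chi\\
(\crys),\ v|p&G(\cO_{F_v})&\cO&Z^\crys&\text{those of }Z^\crys\\
(\tau),\ v|p&G(\cO_{F_v})&\Theta&Z^\tau&Z^\tau\\
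(\ord_n),\ v|p,\ n\in\{0,1\}&\Iw_v&L_n&Z^{\st,n}&\text{those of }Z^{\ord,n}
\end{array}
\]
By \S\ref{sec:galois}, \emph{two admissible components of the same datum never share a branch}. At $v|p$ we will also use the auxiliary data $(\sigma)$, where $\sigma$ is a constituent of $\Theta/\lambda$. For these, $\cK_v=G(\cO_{F_v})$, $V_v=\sigma$ and $Z_v=Z^\sigma$.

Given a datum at each $v\in S$, we put $V=\bigotimes_{v\in S}V_v$ and $\cK=\prod_{v\in S}\cK_v\times\prod_{v\notin S}G(\cO_{F_v})$. We let the letter $V$ stand for the whole collection of data. The groups
\[
H^*(\cK,V)=H^*\bigl(G(F),\Ind_\cK^{G(\A_F^\infty)}V\bigr),
\]
where the induction is that of abstract groups, are finite sums of cohomology groups of arithmetic subgroups of $G(F)$. We use the same notation for other levels and coefficients.

At a place of Iwahori level, let $U_v$ be the Hecke operator of $\diag(\varpi_v,1)$. For the datum $(\ord_n)$, the operator $\mathrm N_{F_v/\Q_p}(\varpi_v)^nU_v$ acts on integral cohomology. The \emph{ordinary part at $v$} is the largest direct summand on which it is invertible. The projection of $L_1/\lambda$ to its lowest weight line is a map $L_1/\lambda\to k=L_0/\lambda$ of $\Iw_v$-modules, since norms of units are $1$ modulo $p$ by (c). It commutes with the normalized action of $\diag(\varpi_v,1)$, and that action kills its kernel. As usual in Hida theory, it follows that
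\begin{equation}\label{hida}
L_1/\lambda\to L_0/\lambda\quad\text{induces an isomorphism on ordinary parts at }v.
\end{equation}

Suppose that $v$ divides $p$ or is a Taylor--Wiles place, so that $q_v+1\in\cO^\times$. The Hecke algebra $\cH_v$ of $(G(F_v),\Iw_v)$ over $\cO$ has generators $s,\Pi$ and relations $(s-q_v)(s+1)=0$, $\Pi^2=1$. We have $U_v=s\Pi$. The element $T_v=s\Pi+\Pi s-(q_v-1)\Pi$ is central, $\cH_v$ is free of rank 4 over $\cO[T_v]$, and
\begin{equation}\label{quadratic}
U_v^2-T_vU_v+q_v=0.
\end{equation}
The idempotent $e_v=(1+s)/(1+q_v)$ cuts out the cohomology of level $G(\cO_{F_v})$, on which $T_v$ is the usual Hecke operator.

\begin{lemma}\label{hecke}
Let $A$ be a local $\cO[T_v]$-algebra in which $T_v^2-(q_v+1)^2$ is a unit. Suppose that $X^2-T_vX+q_v=(X-\alpha)(X-\alpha')$ in $A[X]$, with $\alpha-\alpha'$ a unit. Then there is an isomorphism of $A$-modules $e_vM\cong\ker(U_v-\alpha\mid M)$, functorial in the $\cH_v\otimes_{\cO[T_v]}A$-module $M$.
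\end{lemma}
\begin{proof}
Every character of $\cH_v$ with values in a field sends $T_v$ to $\pm(q_v+1)$. So over the algebraic closure of the residue field of $A$ we get a 4-dimensional algebra without characters, that is, a matrix algebra. Neither $e_v$ nor $U_v$ is scalar in it, since either one generates it together with $\Pi$. Hence $e_v$ and $(U_v-\alpha')/(\alpha-\alpha')$ are idempotents of rank one in the Azumaya algebra $\cH_v\otimes_{\cO[T_v]}A$. This algebra is therefore $M_2(A)$, and the two idempotents are conjugate.
\end{proof}

\subsection{Taylor--Wiles levels}

Let $Q$ be a set of Taylor--Wiles places, and let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}k(v)^\times$. At $v\in Q$ the universal deformation is a sum of two characters. Let $\gamma_v$ be the one whose reduction sends $\Frob_v$ to $\alpha_v$. The characters $\gamma_v\circ\Art$ make $R_Q$ an $\cO[\Delta_Q]$-algebra, and $\Delta_Q$ maps to 1 in $R_\emptyset$.

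Let $\T_Q$ be the polynomial algebra over $\cT[\Delta_Q]$ in variables $T_w$ ($w\notin S\cup Q$) and $U_v$ ($v\in Q$). The homomorphism
\[
\T_Q\to R_Q^\square,\qquad T_w\mapsto\tr\rho^{\mathrm{univ}}(\Frob_w),\quad U_v\mapsto\gamma_v(\Art\varpi_v),
\]
has dense image. Let $\fm_Q$ be the preimage of the maximal ideal.

Let $\cK_0(Q)\subset\cK$ be the subgroup of Iwahori level at $Q$. It maps to $\Delta_Q$ by the ratio of the diagonal entries, ordered so that $\Delta_Q$ acts below through the usual diamond operators. For a $\cT[\Delta_Q]$-module $Y$ of finite cardinality we put
\[
H^i_Q(V,Y)=H^i(\cK_0(Q),V\otimes_\cO Y)_{\fm_Q}.
\]

\begin{prop}\label{perfect}
\begin{enumerate}
\item We have $H^i_Q(V,Y)=0$ for $i>3d$.
\item If $\Delta_Q$ acts trivially on $Y$, then $H^i_Q(V,Y)\cong H^i_\emptyset(V,Y)$, compatibly with the Hecke operators away from $Q$.
\item Suppose that $V$ is free over $\cO$ (resp.\ $k$). There is a bounded complex $C_Q(V)$ of finite free $\cO[\Delta_Q]$-modules (resp.\ $k[\Delta_Q]$-modules), of ranks independent of $Q$, such that $H^*_Q(V,Y)=H^*(C_Q(V)\otimes_{\cO[\Delta_Q]}Y)$ functorially in $Y$. The same holds for ordinary parts.
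\end{enumerate}
\end{prop}
\begin{proof}
Part 1 needs an argument because $G(F)$ may contain elements of order $p$. For $\zeta_p\in F$ such a result is proved in \cite[\S5]{AKT1}; we argue in the manner of \cite{TV}. By passing to a subgroup of index prime to $p$ and filtering the coefficients, we reduce to the coefficients $k$ and a level $\cK'$ which is pro-$p$ above $p$. The cohomology is then the $G(F)$-equivariant cohomology of $X=X_\infty\times G(\A_F^\infty)/\cK'$, where $X_\infty$ is the symmetric space, of dimension $3d$. The stabilizers of points are finite $p$-subgroups of $\PGL_2(\C)$, so are cyclic.

We may assume that $G(F)$ has a subgroup $\mu$ of order $p$. It is unique up to conjugacy. Its centralizer is a torus $A$, which is $\mathbb G_m$ if $\zeta_p\in F$, and otherwise $(\mathrm{Res}_{F(\zeta_p)/F}\mathbb G_m)/\mathbb G_m$ with $[F(\zeta_p):F]=2$. The group $A(F)$ has index at most 2 in the normalizer of $\mu$. The fixed loci of the conjugates of $\mu$ are disjoint, and the action on their complement is free. So for $i>3d$ the restriction map
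\[
H^i_{G(F)}(X,k)\to H^i_{A(F)}(X^\mu,k)
\]
is injective.

The group $A(\A_F)$ acts on the target. Its subgroups $A(F)$ and $A(F\otimes\mathbb R)$ act trivially, the latter because it is connected. An open subgroup of $A(\A_F^\infty)$ also acts trivially, because the $\mu$-fixed points of $G(\A_F^\infty)/\cK'$ form finitely many $A(\A_F^\infty)$-orbits. The action thus factors through $\Gal(L/F(\zeta_p))$ for a finite abelian extension $L/F(\zeta_p)$.

Let $w\notin S\cup Q$ be a place with $\Frob_w\in G_L$. Then $A$ splits at $w$, and the fixed locus of $\mu$ on the tree of $G(F_w)$ is the apartment of $A$. Over $X^\mu$, the correspondence $T_w$ is the disjoint union of the graphs of the two unit translations along this apartment and a space on which $A(F)$ acts freely. This last space contributes nothing in degrees $i>3d$, and the translations act trivially. So $T_w$ acts as 2 in these degrees.

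We can choose $w$ with $\tr\rhobar(\Frob_w)\neq2$. Otherwise $\rhobar(G_L)\subset\SL_2(k)$ would be a normal $p$-subgroup of the absolutely irreducible group $\rhobar(G_{F(\zeta_p)})$. It would then be trivial, making that group abelian. This proves 1.

Part 2 follows from Lemma \ref{hecke}, applied at each $v\in Q$ with $A$ the completion of $\cO[T_v]$ at $T_v=\tr\rhobar(\Frob_v)$ in characteristic $p$. For 3, the cochain complex with coefficients $V\otimes\cO[\Delta_Q]$, localized at $\fm_Q$, has flat terms, and computes $H_Q^*(V,Y)$ after tensoring with $Y$. Its cohomology is finitely generated, and by 1 it can be truncated to a bounded complex with the same properties. Take $C_Q(V)$ to be a minimal model. Its ranks are the numbers $\dim_kH^i_Q(V,k)$, which are independent of $Q$ by 2. For ordinary parts, invert the normalized operators $U_v$ as well.
\end{proof}

Since $\rhobar$ is irreducible, Eisenstein cohomology disappears on localization at $\fm_\emptyset$. We therefore have the following consequence of \cite{Har}; see also \cite[\S2.4]{ACC}.

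\begin{prop}\label{rational}
The systems of Hecke eigenvalues in $H^*(\cK,\cO)_{\fm_\emptyset}\otimes\Qpbar$ are those of the $\cK$-fixed vectors in the cuspidal representations $\pi$ of $G(\A_F)$ of weight 2 with $\overline{r_\iota(\pi)}\cong\rhobar$. They occur only in degrees $d\leq i\leq2d$.
\end{prop}

\subsection{Local-global compatibility}

Let $R_Q^\square(V)$ be the quotient of $R_Q^\square$ obtained by imposing at each $v\in S$ the lifting ring which defines $Z_v$. For the datum $(\ord_n)$, let $\theta_v$ be the function on the generic fibre of $Z^{\st,n}$ given by the trace of Frobenius on the Weil--Deligne representation. Fix $c\geq0$ such that all the functions $p^c\theta_v$ and all the operators $p^cT_v$ are integral.

\begin{prop}\label{lgc}
There is an integer $\nu$, independent of $Q$ and $Y$, with the following property. Let $A$ be the algebra of endomorphisms of $H^*_Q(V,Y)$ generated by $\T_Q$ and by the operators $p^cT_v$ at the places with datum $(\ord_n)$. Then there is an ideal $J\subset A$ with $J^\nu=0$ such that $\T_Q\to A/J$ factors through a continuous homomorphism $R_Q^\square(V)\to A/J$, which sends $p^c\theta_v$ to $p^cT_v$.
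\end{prop}
\begin{proof}
We first state the results for $\GL_2$ that we use. Let $\cK'\subset\GL_2(\widehat\cO_F)$ be the subgroup which is pro-$v$ Iwahori at each $v\in(S-S_p)\cup Q$ and maximal elsewhere. It is neat, by (b). Let $V'$ be a tensor product, over $v|p$, of the standard lattice in an algebraic representation of $\GL_2(\cO_{F_v})$ and a lattice in the representation attached to an inertial type. Consider the cohomology of level $\cK'$ with coefficients $V'$, localized at the ideal attached to $\rhobar$. It carries commuting actions of the unramified Hecke operators, of the operators $t_{v,1}(g),t_{v,2}(g)$ of \cite[\S2.2]{ACC} for $v\in(S-S_p)\cup Q$ and $g$ in the Weil group, and of an order in the Bernstein centre at each $v|p$. On inertia the $t_{v,i}$ are the diamond operators, and $t_{v,1}(\Art\varpi_v)=U_v$. Modulo an ideal whose nilpotence degree is bounded in terms of $[F:\Q]$, the algebra generated by these operators carries a lifting of $\rhobar$ with the following properties.
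\begin{itemize}
\item It is unramified at $w\notin S\cup Q$, and $\Frob_w$ has characteristic polynomial $X^2-T_wX+q_wS_w$. At $v\in(S-S_p)\cup Q$, the characteristic polynomial of $g$ is $(X-t_{v,1}(g))(X-t_{v,2}(g))$. This is \cite[Theorem 3.1.1]{ACC}.
\item At $v|p$ it factors through Kisin's lifting ring of the weight and type prescribed by $V'$. This is the semistable ring for the Steinberg type, and the potentially crystalline ring for the trivial and cuspidal types. An integral element of the Bernstein centre whose associated function on this ring is integral acts through that function. This is \cite[Theorem 1.4]{Hev}, in the precise form given in \S5 of that paper.
\end{itemize}
The hypotheses of these theorems follow from (a), (b) and (c). Note that the primes below $Q$ split in every quadratic subfield of $F$.

Now let $\widetilde\cK$ be the preimage of $\cK_0(Q)$ in $\GL_2(\widehat\cO_F)$. Pullback from $G$ at level $\cK_0(Q)$ to $\GL_2$ at level $\widetilde\cK$ is Hecke equivariant and injective. Indeed, each arithmetic subgroup of $G(F)$ which occurs contains the quotient by $\pm1$ of the corresponding subgroup of $\SL_2(F)$, with index a power of 2. The operators $S_w$ act trivially on the image.

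At $v|p$, Shapiro's lemma replaces $(\Iw_v,L_n)$ by the maximal level with coefficients $L_n\otimes\Ind_{\Iw_v}^{G(\cO_{F_v})}\cO$. This induced module is the direct sum of the trivial and Steinberg types. For the datum $(\sigma)$ we use the algebraic lift of $\sigma$ from \S\ref{sec:local}. So the coefficients are sums of modules $V'\otimes_\cO Y'$, where $V'$ is as above and $Y'$ is a finite module on which $\cK'$ acts trivially.

By the universal coefficient theorem and the Hochschild--Serre spectral sequence, if an ideal of operators kills the localized cohomology of each $(\cK',V')$, then its $2(3d+1)$-th power kills $H^i_Q(V,Y)$ for $i\leq3d$. There is nothing in higher degrees, by Proposition \ref{perfect}. The diamond operators act through $\chi^{\pm1}$ at the places of $S-S_p$, and through $\Delta_Q$ at $Q$. The proposition follows, using Hensel's lemma to identify $t_{v,1}$ with $\gamma_v$ for $v\in Q$.
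\end{proof}

\section{$R=\T$}\label{sec:RT}

We keep the assumptions of \S\ref{sec:cohomology}, and prove the following theorem.

\begin{theorem}\label{intermediate}
Suppose that $\rhobar\cong\overline{r_\iota(\pi)}$, where $\pi$ is cuspidal of weight 2, has trivial central character, is unramified outside $S$, and has an Iwahori-fixed vector at each $v\in S$. Let $\rho:G_{F,S}\to\GL_2(\cO)$ be a lifting of $\rhobar$ of determinant $\epsilon^{-1}$. Suppose that $\rho$ is unipotently ramified at $S-S_p$, and semistable of Hodge--Tate weights $\{0,1\}$ at $S_p$. Then $\rho$ is automorphic of weight 2.
\end{theorem}

\subsection{Patching}

We follow \cite{CG}, using an ultrafilter as in \cite[\S9]{Sch18}. For each $N$ choose $Q_N$ and $b_N$ as in Proposition \ref{presentation}, and a surjection $\Z_p^r\to\Delta_{Q_N}$. Put $S_\infty=\cT[[\Z_p^r]]$. Let $\fn$ be its maximal ideal and $\fa$ the kernel of the augmentation $S_\infty\to\cO$. Fix a non-principal ultrafilter on the set of indices $N$, and write $\ulim$ for ultraproducts. For a finitely generated $S_\infty$-module $Y$ define
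\[
M^i(V,Y)=\varprojlim_n\ulim_NH^i_{Q_N}(V,Y/\fn^nY),\qquad M^i(V)=M^i(V,S_\infty).
\]
For fixed $n$, the groups inside the ultraproduct are defined for large $N$ and have bounded order. Let $M^i_\circ(V)$ be the summand of $M^i(V)$ which is ordinary at every place with datum $(\ord_0)$ or $(\ord_1)$.

The $S_\infty$-algebra $\bT=\prod_N\T_{Q_N}$ acts on all these modules. By the Artin--Rees lemma, short exact sequences of coefficient modules $V\otimes Y$ give long exact sequences of $\bT$-modules. The complexes $C_{Q_N}(V)$ converge to a bounded complex $C_\infty(V)$ of finite free modules over $S_\infty$ or $S_\infty/\lambda$, with $M^*(V,Y)=H^*(C_\infty(V)\otimes Y)$. In particular each $M^i(V,Y)$ is finite over $S_\infty$, and $\bT$ acts on it through a finite $S_\infty$-algebra. Each place $w\notin S$ lies in only finitely many $Q_N$, so $T_w$ acts through an element of $\bT$. Proposition \ref{perfect} gives an isomorphism
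\begin{equation}\label{bottom}
M^*(V,S_\infty/\fa)\cong H^*(\cK,V)_{\fm_\emptyset},
\end{equation}
compatible with the $T_w$ and with ordinary parts.

On the Galois side put $\bR=\varprojlim_n\ulim_NR^\square_{Q_N}/\fm^n$, where $\fm$ denotes the maximal ideal. Let $b$ be the limit of the $b_N$ along the ultrafilter, in the compact ring $R_S[[x_1,\dots,x_g]]$. It is non-degenerate, and there are surjections
\[
R_\infty:=R_S[[x_1,\dots,x_g]]/(b)\longrightarrow\bR\longleftarrow\bT.
\]
The second is $S_\infty$-linear. There is also a natural map $\bR\to R_\emptyset$, which kills $\fa$. We regard $\Spec\bR$ as a closed subset of both $\Spec R_\infty$ and $\Spec\bT$.

For a tuple $Z=(Z_v)_{v\in S}$ of closed subsets of the $\Spec R_{F_v}$, let $Z_\infty$ be its preimage in $\Spec R_\infty$. Put
\[
D=1+3\#S+r-d=\dim S_\infty-d.
\]
By \cite[Lemma 3.3]{BLGHT} and Lemma \ref{domain}, a tuple $C$ of components gives an irreducible set $C_\infty$ of dimension $(1+3\#S+2d)+g-1=D$, with generic point of characteristic 0. Likewise a tuple $B$ of branches gives an irreducible set $B_\infty$ of dimension $D-1$. By faithful flatness, $B_\infty\subset C_\infty$ if and only if $B_v\subset C_v$ for all $v$.

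\begin{lemma}\label{support}
Let $Z=(Z_v)$ be the closed sets attached to the data $V$.
\begin{enumerate}
\item The support of $M^*(V)$ in $\Spec\bT$ lies in $\Spec\bR\cap Z_\infty$.
\item Suppose that $v$ has datum $(\ord_n)$. At each point of characteristic 0 of this support, the only eigenvalue of $T_v$ is $\theta_v$. The points of characteristic 0 of the support of $M^*_\circ(V)$ lie over $Z^{\ord,n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bR(V)$ be defined like $\bR$, but from the rings $R^\square_{Q_N}(V)$. Let $Y$ be finite, and let $l$ bound the lengths of the modules $H_{Q_N}^*(V,Y)$. In the notation of Proposition \ref{lgc}, the map $\T_{Q_N}\to A/J$ factors through $R^\square_{Q_N}(V)/\fm^l$. So an element of $\ker(\bT\to\bR(V))$ acts through $J$ for all $N$ in some set of the ultrafilter. The $\nu$-th power of this kernel therefore kills $M^*(V)$, which proves 1. In the same way $(p^cT_v-y)^\nu$ kills $M^*(V)$ for any $y\in\bT$ lifting $p^c\theta_v$.

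Consider a $\Qpbar$-point of the support of $M_\circ^*(V)$. By \eqref{quadratic}, Frobenius has an eigenvalue with the valuation of $q_v^{-n}$ on the Weil--Deligne representation at $v$. This is the least valuation permitted by the Hodge--Tate weights $\{-n,n+1\}$. The corresponding eigenspace in the filtered module is thus a weakly admissible subobject, and gives a subrepresentation $\alpha\epsilon^n$ with $\alpha$ unramified. Such points are dense in the generic fibre of the support, so 2 follows.
\end{proof}

\subsection{Multiplicities}

Let $M^*$ be a graded $\bT$-module supported on $\Spec\bR$, and let $X\subset\Spec R_\infty$ be irreducible and closed, with generic point $\fp$. When the lengths are finite, we put
\[
\mu(M^*;X)=\sum_i(-1)^i\,\mathrm{length}\,M^i_\fp.
\]
This is understood to be 0 if $\fp\notin\Spec\bR$. We abbreviate $\mu(M_\circ^*(V);X)$ to $\mu(V;X)$.

A \emph{pair} $(V,C)$ consists of a datum from the table at each $v\in S$, together with an admissible component $C_v$ for that datum. By Lemma \ref{support}, the support of $M^*_\circ(V)$ has dimension at most $D$, and its special fibre has dimension at most $D-1$. Its irreducible components of dimension $D$ are all of the form $C_\infty$ for pairs $(V,C)$.

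\begin{lemma}\label{specialize}
Let $(V,C)$ be a pair, and let $B_v$ be a branch of $C_v$ for each $v$. Then $\mu(V/\lambda;B_\infty)$ is a positive integer multiple of $\mu(V;C_\infty)$.
\end{lemma}
\begin{proof}
Let $\mathfrak q$ and $\fp$ be the generic points of $B_\infty$ and $C_\infty$, and let $M=M_\circ^i(V)$. Since admissible components do not share branches, the support of $M_{\mathfrak q}$ lies in $\{\fp,\mathfrak q\}$. By \cite[\S A.2]{Ful},
\[
\mathrm{length}\,(M/\lambda)_{\mathfrak q}-\mathrm{length}\,M[\lambda]_{\mathfrak q}
=\mathrm{length}\,M_\fp\cdot\mathrm{length}\,(R_\infty/(\fp,\lambda))_{\mathfrak q}.
\]
Take the alternating sum over $i$, and use the exact sequences
\[
0\to M^i_\circ(V)/\lambda\to M^i_\circ(V/\lambda)\to M_\circ^{i+1}(V)[\lambda]\to0.\qedhere
\]
\end{proof}

\begin{prop}\label{propagate}
If $\mu(V;C_\infty)\neq0$ for one pair $(V,C)$, then this holds for every pair.
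\end{prop}
\begin{proof}
Fix $v\in S$, and fix the data, the components, and a branch of each component at the other places of $S$. Call two choices of datum and admissible component at $v$ \emph{linked} if the resulting multiplicities are both zero or both non-zero. It is enough to show that all choices at $v$ are linked.

If $v\nmid p$, the two coefficient systems agree modulo $\lambda$, and every branch of a component of $Z^1$ is a branch of $Z^{\chi_v}$. By Lemma \ref{specialize}, every component of $Z^1$ is linked to $Z^{\chi_v}$. Now let $v|p$. There are three steps.

\emph{Every component for $(\crys)$ is linked to $Z^\tau$.} Let $B_v$ be a branch of a component of $Z^\crys$. By Propositions \ref{weights} and \ref{cuspidal}, it is a branch of the component $Z^\tau$. Write $V^v$ for the coefficients away from $v$, and $n_\sigma$ for the multiplicity of $\sigma$ in $\Theta/\lambda$. The long exact sequences give
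\[
\mu(\Theta/\lambda\otimes V^v;B_\infty)=\sum_\sigma n_\sigma\,\mu(\sigma\otimes V^v;B_\infty).
\]
Every $\sigma$ here has dimension less than $q_v$. If $\sigma$ is non-trivial, its term vanishes, by Proposition \ref{weights} and Lemma \ref{support}. The sum is therefore $n_{\mathbf 1}\,\mu(k\otimes V^v;B_\infty)$, and $n_{\mathbf 1}>0$. Apply Lemma \ref{specialize} to both sides.

\emph{The components $C^\ord$ and $C^\st$ for $(\ord_0)$ are linked to $Z^{\ord,1}$.} By \eqref{hida}, the module $M_\circ^*(V/\lambda)$ is the same for $(\ord_0)$ and $(\ord_1)$. Apply Lemmas \ref{ordinary} and \ref{specialize}.

\emph{The component $C^\ord$ for $(\crys)$ is linked to $C^\ord$ for $(\ord_0)$.} Let $V'$ and $V$ be the respective data, and let $\fp$ be the generic point of $C_\infty$, where $C_v=C^\ord$. Let $M$ be the summand of $M^i(V)$ obtained by taking ordinary parts only at the places other than $v$. It is an $\cH_v$-module, with $e_vM=M_\circ^i(V')$. We may assume that $\fp$ lies in its support.

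By Lemma \ref{support}, the image $A$ of $\bT_\fp[T_v]$ in $\End(M_\fp)$ is an Artinian local ring. In its residue field the roots of $X^2-T_vX+q_v$ are $\alpha(\Frob)$ and $q_v/\alpha(\Frob)$, with $\alpha$ as in Lemma \ref{ordinary}. As $\alpha(\Frob)$ is transcendental over $E$, these roots are distinct and lift to $A$, and $T_v^2-(q_v+1)^2$ is a unit. So Lemma \ref{hecke} applies.

The eigenvalues of $U_v$ on the ordinary part of $M$ are units in the normalization of $\bT/\fp$, and those on its complement are not. The first root is a unit and the second is not. Hence the eigenspace for the first root is $M^i_\circ(V)_\fp$. We conclude that $M_\circ^i(V')_\fp\cong M^i_\circ(V)_\fp$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intermediate}]
Choose the datum $(\chi)$ with $\chi=1$ at each place of $S-S_p$. At $v|p$ choose $(\crys)$ if $\pi_v$ is unramified, and $(\ord_0)$ otherwise. In the latter case $\pi_v$ is an unramified twist of the Steinberg representation, and $U_v$ acts on its Iwahori-fixed line by $\pm1$.

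By Proposition \ref{rational} and \eqref{bottom}, the ordinary part of $C_\infty(V)$, localized at $\fa$, has a non-zero minimal model over the regular local ring $(S_\infty)_\fa$, concentrated in degrees $[d,2d]$. By Lemma \ref{support}, its cohomology has support of codimension at least $d$. By \cite[Lemma 6.2]{CG}, this cohomology is concentrated in degree $2d$, and its support has codimension exactly $d$. Choose a prime of height $d$ in that support, and a prime $\fp$ above it in the support of $M_\circ^{2d}(V)$ over $\bT$. Then $\dim\bT/\fp=D$, so $\fp$ is the generic point of $C_\infty$ for some pair $(V,C)$. Only degree $2d$ contributes to $\mu(V;C_\infty)$, which is therefore non-zero. By Proposition \ref{propagate}, the multiplicity of every pair is non-zero.

Let $x\in\Spec\bR$ be the point given by $\bR\to R_\emptyset\to\cO$, the second map classifying $\rho$. We now change the data at $v|p$, choosing $(\crys)$ if $\rho|_{G_{F_v}}$ is crystalline and $(\ord_0)$ otherwise. By Lemma \ref{ordinary}, there is a pair $(V,C)$ with these data such that $x\in C_\infty$. Hence $x$ lies in the support of $M^*(V)$.

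The ideal $\fa$ is generated by a regular sequence which vanishes at $x$. Dividing by its members one at a time, the long exact sequences and Nakayama's lemma show that $x$ lies in the support of $M^*(V,S_\infty/\fa)$. By \eqref{bottom}, the eigenvalues $T_w\mapsto\tr\rho(\Frob_w)$ occur in $H^*(\cK,\cO)_{\fm_\emptyset}[1/p]$. Proposition \ref{rational} and the Chebotarev density theorem complete the proof.
\end{proof}

\section{Deduction of the main theorem}\label{sec:deduction}

We use soluble base change in the form of \cite[Proposition 6.5.13]{ACC}. If $F'/F$ is a soluble Galois extension, each field being totally real or CM, and $\rho|_{G_{F'}}$ is irreducible, then $\rho$ is automorphic of weight 2 if and only if $\rho|_{G_{F'}}$ is.

Suppose that $F$ is imaginary CM, and that $\rhobar$ is decomposed generic and irreducible over $F(\zeta_p)$. We can choose a finite set $\Sigma$ of primes, avoiding any given finite set, with the following properties. It contains a prime witnessing genericity, and the Frobenius elements above $\Sigma$ meet every conjugacy class of the Galois group cut out by $\rhobar$ and $\zeta_p$. Both properties of $\rhobar$ then persist in any extension in which the places above $\Sigma$ split completely. We only use extensions of this kind. By \cite[Lemma 4.1.2]{CHT}, applied to $F^+$, there are soluble CM extensions of this kind whose completions at finitely many other places contain prescribed extensions.

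\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorem 1.1]{KT} we may assume that $F$ is imaginary. The character $\epsilon\det\rho$ has finite order. The obstruction to its having a square root lies in $H^2(F,\pm1)$, and is locally trivial wherever $\rho$ is unramified. It is killed by an extension with even local degrees at the remaining places. After such an extension we can twist $\rho$ and $\pi$ so that $\det\rho=\epsilon^{-1}$. The central character of $\pi$ then has $p$-power order. As $p$ is odd, a further twist of $\pi$ by a character of $p$-power order makes it trivial.

Choose a finite set of primes containing $p$, at least two others, and all those below places where $\rho$ or $\pi$ ramifies. Let $S$ always denote the set of places above these primes. After a soluble CM extension, we can assume the following for each $v\in S$:
\begin{itemize}
\item $\rhobar|_{G_{F_v}}$ is trivial, and $\pi_v$ has an Iwahori-fixed vector;
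\item if $v\nmid p$, then $\rho|_{G_{F_v}}$ is unipotently ramified;
\item if $v|p$, then $\rho|_{G_{F_v}}$ is semistable, and $F_v$ satisfies the hypotheses of Proposition \ref{cuspidal}.
\end{itemize}
These conditions persist under further extensions. A totally real cyclic extension of $F^+$ of degree 5, split above $p$ and $\Sigma$, gives the bound on local degrees in assumption (c) of \S\ref{sec:cohomology}. Finally we adjoin three suitable imaginary quadratic fields, as in the proof of \cite[Theorem 6.1.1]{ACC}, to obtain assumption (b). Theorem \ref{intermediate} now applies, and we descend to the original field one extension at a time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{five}]
By soluble descent we may replace $F$ by the CM field $F(\zeta_5)$. The obstruction to lifting the projective representation $G_F\to\PSL_2(\F_5)$ to $\SL_2(\F_5)$ lies in $H^2(F,\pm1)$, and we kill it as above. After twisting $\rho$ by a character of finite order, we can then assume that $\rhobar$ takes values in $\SL_2(\F_5)$. In particular $\rhobar$ is self-dual, and its determinant is $\overline\epsilon=1$.

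We now use \cite[Proposition 6.1.5]{CN}, which rests on \cite[\S9]{AKT1}. It applies to a decomposed generic representation $G_F\to\GL_2(\F_5)$ of cyclotomic determinant, over an imaginary CM field. It provides a soluble CM extension $L/F$, linearly disjoint from any given finite Galois extension, over which the representation remains decomposed generic and is the 5-torsion of a modular elliptic curve without complex multiplication. Take $L$ disjoint from the field cut out by $\rhobar$. Then $\rho|_{G_L}$ satisfies the hypotheses of Theorem \ref{main}, and so $\rho$ is automorphic.

Finally, suppose that $F$ is totally real and $\rhobar$ is exceptional. It remains exceptional over the totally real Galois closure $\widetilde F$ \cite[Lemma 3.1]{KT}. Its projective image over both $F(\zeta_5)$ and $\widetilde F(\zeta_5)$ is therefore $\PSL_2(\F_5)$. By Lemma \ref{generic}, $\rhobar|_{G_{F(\zeta_5)}}$ is decomposed generic, and the first assertion applies.
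\end{proof}

\begin{thebibliography}{BLGHT}

\bibitem[ACC+]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor and J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne and D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

\bibitem[AKT1]{AKT1} P. Allen, C. Khare and J. Thorne, \emph{Modularity of $\GL_2(\F_p)$-representations over CM fields}, arXiv:1910.12986.

\bibitem[AKT2]{AKT2} P. Allen, C. Khare and J. Thorne, \emph{Modularity of $\PGL_2(\F_p)$-representations over totally real fields}, arXiv:2104.14732.

\bibitem[BLGG]{BLGG} T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{Congruences between Hilbert modular forms: constructing ordinary lifts}, Duke Math. J. 161 (2012).

\bibitem[BLGHT]{BLGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).

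\bibitem[CDM]{CDM} X. Caruso, A. David and A. M\'ezard, \emph{Vari\'et\'es de Kisin stratifi\'ees et d\'eformations potentiellement Barsotti--Tate}, arXiv:1506.08401.

\bibitem[CEGS1]{CEGS1} A. Caraiani, M. Emerton, T. Gee and D. Savitt, \emph{Local geometry of moduli stacks of two-dimensional Galois representations}, arXiv:2207.14337.

\bibitem[CEGS2]{CEGS2} A. Caraiani, M. Emerton, T. Gee and D. Savitt, \emph{The geometric Breuil--M\'ezard conjecture for two-dimensional potentially Barsotti--Tate Galois representations}, arXiv:2207.05235.

\bibitem[CG]{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[CN]{CN} A. Caraiani and J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

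\bibitem[DDT]{DDT} H. Darmon, F. Diamond and R. Taylor, \emph{Fermat's last theorem}, in Elliptic curves, modular forms and Fermat's last theorem, International Press, 1997.

\bibitem[Die]{Die} L. Dieulefait, \emph{How to facet a gemstone: from potential modularity to modularity lifting}, arXiv:2611.32569.

\bibitem[EG]{EG} M. Emerton and T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Ger]{Ger} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).

\bibitem[GK]{GK} T. Gee and M. Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).

\bibitem[GLS]{GLS} T. Gee, T. Liu and D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).

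\bibitem[Har]{Har} G. Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$}, Invent. Math. 89 (1987).

\bibitem[Hev]{Hev} B. Hevesi, \emph{Ordinary parts and local-global compatibility at $\ell=p$}, arXiv:2311.13514.

\bibitem[HLTT]{HLTT} M. Harris, K.-W. Lan, R. Taylor and J. Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).

\bibitem[Kis08]{Kis08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Kis09]{Kis09} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[KT]{KT} C. Khare and J. Thorne, \emph{Automorphy of some residually $S_5$ Galois representations}, arXiv:1503.03796.

\bibitem[Nek]{Nek} J. Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[OAI]{OAI} OpenAI, \emph{Modularity of elliptic curves over imaginary quadratic fields}, preprint, 2026, \texttt{github.com/openai/math}.

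\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Sch18]{Sch18} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[Sno]{Sno} A. Snowden, \emph{Singularities of ordinary deformation rings}, Math. Z. 288 (2018).

\bibitem[Tay]{Tay} R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. II}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Tho]{Tho} J. Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL(2)$}, arXiv:2608.07186.

\bibitem[TV]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\end{thebibliography}

\end{document}
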